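\documentclass[reqno,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\rS}{\mathbb{S}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Resolving conical singularities by Ricci expanders]{Resolving conical singularities by arbitrary asymptotically conical gradient expanding Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every asymptotically conical gradient expanding Ricci soliton can be used to start the Ricci flow from a compact space with conical singularities. No curvature sign and no stability is required of the soliton. We ask only that the initial metric approach its tangent cones at the rate $o(|\log r|^{-2})$, and no rate is needed if the soliton is nondegenerate. Combined with a theorem of Bamler--Chen, this gives a Ricci flow out of every four-dimensional conical space with the above rate whose links are diffeomorphic to spherical space forms and whose scalar curvature is bounded below. We also show that an unstable expander produces a continuum of distinct flows out of the same space. Finally, in every dimension $n\geq4$ we find unstable asymptotically conical expanders with positive scalar curvature, which answers a question of Deruelle--Ozuch--Schulze.
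\end{abstract}

\maketitle

\section{Introduction}

A {\it gradient expanding Ricci soliton}, or {\it expander}, is a complete connected Riemannian manifold $(N^n,\bar g)$, $n\geq 3$, with a smooth function $f$ such that, after scaling,
\begin{equation}\label{eq:soliton}
	Rc+\na^2f=-\tfrac12\bar g.
\end{equation}
An asymptotically conical expander generates a self-similar Ricci flow whose initial condition is its asymptotic cone. Such solitons were constructed by Bryant \cite{Bryant}, Cao \cite{Cao} and Feldman--Ilmanen--Knopf \cite{FIK}. General existence theorems are due to Deruelle \cite{Der16} for positively curved cones, to Conlon--Deruelle--Sun \cite{CDS} for K\"ahler cones with a smooth canonical model, and to Bamler--Chen \cite{BC} for cones over $\rS^3/\Gamma$ with nonnegative scalar curvature.

Much of the interest in these solitons comes from the proposal that they should restart the Ricci flow after a conical singularity has formed \cite{FIK,GS,AK,BC}. For this, one has to pass from the exact cone to a compact space which is only asymptotic to the cone at a point. Gianniotis--Schulze \cite{GS} did so for cones with positive curvature operator. They glued in a small copy of Deruelle's expander and controlled the resulting flows with the stability theorem of Deruelle--Lamm \cite{DL}. Lavoyer \cite{Lav} extended their construction to singularities along a curve.

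The stability in question is governed by the weighted Lichnerowicz operator
\begin{equation}\label{eq:L}
	Lu=\Delta_fu+2Rm(u),\qquad \Delta_f=\Delta-\na_{\na f},\qquad Rm(u)_{ij}=R_{ikjl}u_{kl},
\end{equation}
acting on symmetric $2$-tensors in $L^2_f=L^2(e^{-f}dV)$. On an asymptotically conical expander its spectrum is discrete. The {\it index} is the number of positive eigenvalues, counted with multiplicity. The expander is {\it unstable} if its index is positive, {\it nondegenerate} if $\ker L=0$, and {\it strictly stable} if $L<0$.

Strict stability is known for K\"ahler expanders \cite{LT} and for weakly PIC1 expanders \cite{CLL}. In dimension three, the Hamilton--Ivey type theorem of Cao--Xie \cite{CX} shows that an expander whose cone has positive scalar curvature has positive sectional curvature, so it too is strictly stable. In dimension four, the pinching theorems of \cite{CX} need a curvature hypothesis in the interior, and the Bamler--Chen expanders, which come from degree theory, are not known to be stable. Deruelle--Ozuch--Schulze \cite{DOS} recently showed that an unstable expander gives rise to many flows out of the exact cone. They record the expectation that stability is central to both existence and uniqueness for initial data with conical singularities.

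In this paper, we show that existence does not depend on stability. We use the following terminology.

\begin{defn}\label{defn:space}
A compact metric space $X$ is an $n$-dimensional {\it conical space} if it is the completion of a smooth Riemannian $n$-manifold $(X^\circ,g_0)$, the set $Z=X\setminus X^\circ$ is finite, and the following holds. Each $z\in Z$ has a punctured neighborhood of the form $(0,r_0)\times\Sigma_z$, with $\Sigma_z$ closed, carrying a cone metric $g_c=dr^2+r^2g_{\Sigma_z}$ such that
\[
	\kappa(s):=\max_{z\in Z}\ \sup_{r\leq s}\ \sum_{j=0}^3r^j\,|\na^j_{g_c}(g_0-g_c)|_{g_c}\longrightarrow0\qquad\text{as }s\to0.
\]
\end{defn}

\begin{defn}\label{defn:flow}
For each $z\in Z$, let $N_z$ be an expander asymptotic to the cone at $z$. A {\it Ricci flow out of $X$ modeled on $(N_z)$} consists of a smooth Ricci flow $g(t)$, $0<t\leq T$, on a closed manifold $M$ and an open embedding $\Theta:X^\circ\to M$ such that
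\begin{itemize}
	\item[(i)] as $t\to0$, $\Theta^*g(t)\to g_0$ in $C^\infty_{\rm loc}(X^\circ)$ and $(M,g(t))\to X$ in the Gromov--Hausdorff sense;
	\item[(ii)] $|Rm|\leq C/t$;
	\item[(iii)] for each $z$ there are points $x_t\in M$ converging to $z$ such that $(M,t^{-1}g(t),x_t)$ converges smoothly to $N_z$ in the pointed Cheeger--Gromov sense.
\end{itemize}
We also allow the $N_z$ to be orbifolds with finitely many singular points. In that case $M$ is an orbifold with the same singular points.
\end{defn}

Our main result is the following.

\begin{thm}\label{thm:main}
Let $X$ be a conical space and, for each $z\in Z$, let $N_z$ be any asymptotically conical gradient expanding Ricci soliton asymptotic to the cone at $z$. Suppose that either
\begin{itemize}
	\item[(a)] $\kappa(r)=o(|\log r|^{-2})$ as $r\to0$, or
	\item[(b)] every $N_z$ is nondegenerate.
\end{itemize}
Then there is a Ricci flow out of $X$ modeled on $(N_z)$. It is defined on the space $M$ obtained from $X$ by replacing a conical neighborhood of each $z$ with $N_z$.
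\end{thm}

\begin{rmk}
Condition (a) holds whenever $\kappa(r)=O(r^\gamma)$ for some $\gamma>0$. Theorem \ref{thm:main} does not cover a degenerate expander together with a slower rate. The exponent $2$ is the natural limit of the method: a neutral mode is modeled by $u'=u^2+A\tau^{-2}$, which has no solution defined near $\tau=-\infty$ when $A>1/4$. For related results on the network flow and the mean curvature flow, see \cite{LMPS,CDHS}.
\end{rmk}

Together with the existence theorem of Bamler--Chen \cite{BC}, this yields a short time existence theorem in dimension four whose only curvature hypothesis is on the scalar curvature.

\begin{cor}\label{cor:4D}
Let $X$ be a $4$-dimensional conical space with $\kappa(r)=o(|\log r|^{-2})$. Suppose that every link $\Sigma_z$ is diffeomorphic to a spherical space form and that the scalar curvature of $g_0$ is bounded below. Then there is a Ricci flow out of $X$, with $|Rm|\leq C/t$, on a closed orbifold homeomorphic to $X$. If all links are diffeomorphic to $\rS^3$, this orbifold is a smooth manifold.
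\end{cor}

Our next result shows that instability does affect uniqueness. Two flows $(M,g_i(t),\Theta_i)$, $i=1,2$, out of $X$ are {\it equivalent} if there is a diffeomorphism $D$ of $M$ with $D\circ\Theta_1=\Theta_2$ and $D^*g_2(t)=g_1(t)$ for all small $t$.

\begin{thm}\label{thm:nonunique}
In Theorem \ref{thm:main}, suppose that the $N_z$ are smooth, and let $I$ be the sum of their indices. Then there is a family of pairwise inequivalent Ricci flows out of $X$, parametrized by a ball in $\R^I$, all of which are modeled on $(N_z)$.
\end{thm}

\begin{rmk}
Theorem \ref{thm:nonunique} is the counterpart, for compact conical spaces, of the construction in \cite[Theorem A]{DOS} for exact cones.
\end{rmk}

Cones formed by a Ricci flow on a closed manifold have nonnegative scalar curvature. One might hope that this rules out instability, as \cite{CX} suggests in dimension three. An unstable four-dimensional expander is given in \cite{DOS}, drawing on the cohomogeneity one solitons studied by Rajan \cite{Rajan}. It is left open there whether an unstable expander of dimension at least four can have positive scalar curvature. We show that it can.

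\begin{thm}\label{thm:unstable}
For every $n\geq4$ there is an unstable asymptotically conical gradient expanding Ricci soliton on $\R^2\times\rS^{n-2}$ such that both the soliton and its asymptotic cone have positive scalar curvature.
\end{thm}

\begin{cor}\label{cor:nonunique}
For every $n\geq4$ there is an $n$-dimensional conical space with positive scalar curvature out of which there is a continuum of inequivalent smooth Ricci flows. They are all defined on $\rS^2\times\rS^{n-2}$ and modeled on the same expanders.
\end{cor}

To prove Theorem \ref{thm:main}, we do not flow a sequence of smooth approximations, since such flows may leave an unstable expander in an arbitrarily short time. Instead we solve the Ricci--DeTurck equation on all of $(0,T]$ at once. The stable and neutral modes are integrated forward from $t=0$, and the unstable modes backward from $t=T$. This is the classical Lyapunov--Perron method for invariant manifolds, and \cite{DOS} rests on the same circle of ideas. The additional difficulty here is that the error caused by $g_0-g_c$ decays only polynomially on the expander, so it is far from lying in $L^2_f$. We first remove this error by the maximum principle, up to a compactly supported remainder, and apply spectral theory only to the remainder.

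\medskip
\noindent{\bf Organization of the Paper.} Section \ref{sec:pre} collects the facts we need about expanders and the Ricci--DeTurck flow. Section \ref{sec:linear} constructs an approximate solution and inverts the linearized equation. Theorem \ref{thm:main} and Corollary \ref{cor:4D} are proved in Section \ref{sec:existence}, and Theorem \ref{thm:nonunique} in Section \ref{sec:nonunique}. Section \ref{sec:examples} proves Theorem \ref{thm:unstable} and Corollary \ref{cor:nonunique}, using a computation on the Schwarzschild metric given in the Appendix.

\section{Preliminaries}\label{sec:pre}

We write $Rm$, $Rc$ and $R$ for the Riemann, Ricci and scalar curvatures, and
\[
	\Delta_{L,g}h=\Delta h+2Rm(h)-Rc\circ h-h\circ Rc
\]
for the Lichnerowicz Laplacian of $g$. Near an orbifold point, all local estimates are made in a uniformizing chart.

\subsection{Asymptotically conical expanding Ricci solitons}\label{subsec:ac}

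\begin{defn}\label{defn:ac}
An expander $(N,\bar g,f)$ is {\it asymptotic to the cone} $g_c=dr^2+r^2g_\Sigma$ if the complement of a compact set can be identified with $(R_0,\infty)\times\Sigma$, with $r\to\infty$ at infinity in $N$, so that
\[
	\na f=-\tfrac r2\pa_r,\qquad|\na^j_{g_c}(\bar g-g_c)|_{g_c}=O(r^{-2-j})\quad\text{for all }j\geq0.
\]
\end{defn}

By \cite[Section 3.1]{CDS}, such coordinates exist on every end along which $|\na^jRm|=O(d^{-2-j})$ for all $j$, where $d$ is the distance from a fixed point.

The field $\na f$ is complete. Its flow extends the above coordinates to an open embedding $(0,\infty)\times\Sigma\subset N$ on which $\na f=-\frac r2\pa_r$. We put $r=0$ on the complement of the image. Let $\varphi_t$ be the flow of $t^{-1}\na f$ with $\varphi_1={\rm id}$. Then $r\circ\varphi_t=r/\sqrt t$, the sets $\{r\leq s\}$ are compact, and
\[
	\bar g(t)=t\varphi_t^*\bar g,\qquad t>0,
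\]
is a Ricci flow. By scaling, $\bar g(t)$ is uniformly equivalent to $g_c$ on $\{r\geq\sqrt t\}$, and there
\begin{equation}\label{eq:asymp}
	|\na_{g_c}^j(\bar g(t)-g_c)|\leq C_j\,t\,r^{-2-j}.
\end{equation}
In particular, $\bar g(t)$ is smooth up to $t=0$ on $\{r>0\}$.

We shall use the following existence theorem.

\begin{lem}[Bamler--Chen \cite{BC}]\label{lem:BC}
Every cone with nonnegative scalar curvature whose link is diffeomorphic to $\rS^3/\Gamma$ is the asymptotic cone of a gradient expanding Ricci soliton on $\R^4/\Gamma$.
\end{lem}

\subsection{The weighted Lichnerowicz operator}\label{subsec:L}

Put $\tau=\log t$. By \eqref{eq:soliton}, $\mathcal L_{\na f}u=\na_{\na f}u-Rc\circ u-u\circ Rc-u$. Hence the tensor $h(t)=t\varphi_t^*u(\tau)$ satisfies
\begin{equation}\label{eq:conj}
	(\pa_t-\Delta_{L,\bar g(t)})h=\varphi_t^*\big((\pa_\tau-L)u\big),\qquad|h|_{\bar g(t)}=|u|_{\bar g}\circ\varphi_t.
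\end{equation}
The operator $L$ on $L^2_f$ is unitarily equivalent to $\Delta+2Rm+\frac12\Delta f-\frac14|\na f|^2$ on $L^2$, whose potential tends to $-\infty$. So $L$ is self-adjoint and bounded above, and it has discrete spectrum (cf. \cite{Der15}). We write $\Pi_+$, $\Pi_0$ and $\Pi_-$ for the projections onto its positive, zero and negative spectral subspaces. The first two have finite rank.

Let $U=-f+{\rm const}$ with $U\geq1$. Then $U$ is comparable to $1+r^2$. The identities $\Delta f=-R-\frac n2$ and $R+|\na f|^2+f={\rm const}$ give $\Delta_fU=U+O(1)$ and $|\na U|^2=U+O(1)$. Therefore
\[
	\Delta_fU^{-a}=-aU^{-a}+O(U^{-a-1}).
\]
Choose $q=C/U$ such that $2\langle Rm(u),u\rangle\leq q|u|^2$. Then choose a function $V\in C_c^\infty(N)$, $V\geq0$, such that
\begin{equation}\label{eq:barrier}
	(\Delta_f+q-V)U^{-a}\leq-\tfrac14U^{-a}\quad\text{on }N,\qquad a\in\{\tfrac12,1\}.
\end{equation}

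\begin{lem}\label{lem:semigroup}
The semigroup $K_s=e^{s(L-V)}$ has norm at most $e^{-s/4}$ on $L^2_f$. For $a\in\{\frac12,1\}$, its kernel can be applied to any tensor with $|u|\leq U^{-a}$, and then $|K_su|\leq e^{-s/4}U^{-a}$. Moreover, every eigentensor of $L$ with nonnegative eigenvalue is $O(U^{-1})$.
\end{lem}

\begin{proof}
By Kato's inequality, the kernel of $K_s$ is dominated by the minimal heat kernel $k_s$ of $\Delta_f+q-V$. By \eqref{eq:barrier} and the maximum principle on an exhaustion of $N$,
\[
	\int_Nk_s(x,\cdot)\,U^{-a}e^{-f}dV\leq e^{-s/4}U^{-a}(x).
\]
This gives the pointwise bound, and Schur's test gives the $L^2_f$ bound. If $Lu=\mu u$ with $\mu\geq0$, then $u=\int_0^\infty e^{-\mu s}K_s(Vu)\,ds$. Since $Vu$ has compact support, $u=O(U^{-1})$.
\end{proof}

\subsection{The Ricci--DeTurck flow}\label{subsec:DT}

Let $G(t)$ be any family of metrics. The Ricci--DeTurck flow with background $G(t)$ is
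\begin{equation}\label{eq:DT}
	\pa_t\hat g=-2Rc(\hat g)+\mathcal L_W\hat g,\qquad W^k=\hat g^{ij}\big(\Gamma(\hat g)^k_{ij}-\Gamma(G)^k_{ij}\big).
\end{equation}
If $\pa_t\psi_t=-W\circ\psi_t$, then $g(t)=\psi_t^*\hat g(t)$ is a Ricci flow, and $\psi_t:(M,g(t))\to(M,G(t))$ solves the harmonic map heat flow. For $\hat g=G+h$, equation \eqref{eq:DT} reads
\begin{equation}\label{eq:h}
	Ph=E+Q(h),\qquad P=\pa_t-\Delta_{L,G},\qquad E=-2Rc(G)-\pa_tG.
\end{equation}
Here, by \cite[Lemma 2.1]{Shi},
\begin{equation}\label{eq:Q}
	Q(h)=(\hat g^{ij}-G^{ij})\na_i\na_jh+\na h*\na h+Rm(G)*h*h,
\end{equation}
where $\na$ is the connection of $G$ and the contractions $*$ have coefficients depending smoothly on $h$.

\section{The linearized equation}\label{sec:linear}

To lighten the notation, we assume that $X$ has one singular point, with expander $N$. In general, take $N$ to be the disjoint union of the $N_z$; the arguments are unchanged. After scaling $X$, we may assume that $r_0>4$ and that $\kappa(4)$ is as small as we like. The time $T>0$ will be small, and constants $C$ do not depend on $T$.

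\subsection{The approximate solution}

Form $M$ by gluing $X^\circ\setminus\{r\leq1\}$ to $\{r<4\}\subset N$ along $(1,4)\times\Sigma$. By Section \ref{subsec:ac}, all of $X^\circ$ is then an open subset of $M$. Sets of the form $\{r\geq s\}\subset M$ are understood to include the part of $X^\circ$ outside the conical chart.

Fix a cutoff function $\zeta$ with $\zeta=1$ on $[0,\frac12]$ and $\zeta=0$ on $[1,\infty)$, and write $\zeta_s=\zeta(r/s)$. Define metrics $G(t)$ on $M$ by
\[
	G(t)=\begin{cases}\bar g(t)+(1-\zeta_{2\sqrt t})(g_0-g_c)&\text{on }\{r\leq\frac12\},\\[2pt]
	g_0+\zeta_1\,(\bar g(t)-g_c)&\text{on }\{r\geq2\sqrt t\}.\end{cases}
\]
The two formulas agree on the overlap. On $X^\circ$ the family $G(t)$ is smooth up to $t=0$, with $G(0)=g_0$. Set
\[
	\rho=\big(\min\{r,1\}^2+t\big)^{1/2}\ \text{ on }M,\qquad\rho=(r^2+t)^{1/2}\ \text{ on }N,\qquad\sigma=\frac{\sqrt t}{\rho}\leq1.
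\]
On $N$, the function $\sigma$ is comparable to $U^{-1/2}\circ\varphi_t$.

The rescaled families $t^{-1}G(ts)$, $s\in[\frac14,1]$, have uniformly bounded geometry in $C^3$. Fix $\alpha\in(0,1)$ and a small $c_0>0$. For $j=0,2$, let $|h|_j(x,t)$ be the parabolic $C^{j,\alpha}$ norm of $t^{-1}h(ts)$, measured with respect to $t^{-1}G(t)$, on the cylinder $B_{G(t)}(x,c_0\sqrt t)\times\{\frac12\leq s\leq1\}$. Thus $|h|_2$ controls
\[
	|h|+\sqrt t\,|\na h|+t\,|\na^2h|+t\,|\pa_th|.
\]
We take $c_0$ so small that $\rho\leq2\rho(x,t)$ on this cylinder. The interior Schauder estimate bounds $|h|_2(x,t)$, with a uniform constant, by the supremum of $|h|+t|Ph|_0$ over a slightly larger backward cylinder. We use the same notation on $(N,\bar g(t))$.

Put $e(t)=\kappa(2t^{1/4})+t^{1/4}$. Considering the cases $\rho\leq t^{1/4}$ and $\rho\geq t^{1/4}$ separately, we find
\begin{equation}\label{eq:e}
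	(\kappa(2\rho)+\rho)\,\sigma\leq Ce(t).
\end{equation}

\begin{lem}\label{lem:error}
The error term in \eqref{eq:h} satisfies $t|E|_0\leq Ce(t)\sigma$.
\end{lem}

\begin{proof}
On $\{r\leq\sqrt t\}$ we have $E=0$. On $\{\sqrt t\leq r\leq\frac12\}$, the metric $G$ differs from the Ricci flow $\bar g(t)$ by a tensor of size $O(\kappa(r))$ in $C^3$ at scale $r$. The time derivative of this tensor is $O(\kappa(r)/t)$ and is supported in $\{r\leq2\sqrt t\}$. On $\{r\geq\frac14\}$, the tensor $E$ is smooth up to $t=0$. Altogether $|E|_0\leq C(\kappa(2\rho)+\rho)\rho^{-2}$, and the lemma follows from \eqref{eq:e}.
\end{proof}

\subsection{Weighted spaces}

Fix $\vartheta>0$ such that every nonzero eigenvalue of $L$ has absolute value at least $2\vartheta$. We choose a nondecreasing function $\nu:(0,t_0]\to(0,1]$ such that
\begin{equation}\label{eq:nu}
	t^{-\vartheta}\nu(t)\text{ is nonincreasing},\qquad\nu(t)\to0\ \text{ and }\ \frac{e(t)}{\nu(t)}\to0\quad\text{as }t\to0,
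\end{equation}
together with a weight $w$. For $t_0$ small, the following choices have these properties:
\begin{align*}
	&\text{in case (a):}&\nu(t)&=|\log t|^{-2},&w&=\nu\sigma+\sqrt\nu\,\sigma^2;\\
	&\text{in case (b):}&\nu(t)&=\sup_{t\leq t'\leq t_0}(t/t')^{\vartheta}\sqrt{e(t')},&w&=\nu\sigma.
\end{align*}
The extra term in case (a) makes room for the neutral modes. In both cases,
\begin{equation}\label{eq:w}
	w\leq2\sqrt\nu\,\sigma,\qquad\text{and so}\qquad w^2\leq4\nu\sigma.
\end{equation}
Let $\cX$ and $\cY$ be the Banach spaces of symmetric $2$-tensors on $M\times(0,T]$ with the norms
\[
	\|h\|_{\cX}=\sup\frac{|h|_2}{w},\qquad\|F\|_{\cY}=\sup\frac{t\,|F|_0}{\nu\sigma}.
\]
Define $\cX_N$ and $\cY_N$ on $N\times(0,T]$ in the same way.

\subsection{A right inverse on the expander}

\begin{lem}\label{lem:model}
The operator $\bar P=\pa_t-\Delta_{L,\bar g(t)}$ has a linear right inverse $\cS_N:\cY_N\to\cX_N$ whose norm is bounded independently of $T$.
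\end{lem}

\begin{proof}
Put $\tau_0=\log T$ and regard $\nu$ as a function of $\tau$. By \eqref{eq:conj} and the Schauder estimate for $\bar P$, it suffices to solve
\[
	(\pa_\tau-L)u=F\quad\text{on }N\times(-\infty,\tau_0],\qquad\text{where }|F|\leq\nu U^{-1/2},
\]
weakly and linearly in $F$, with $|u|\leq C\nu U^{-1/2}+C\sqrt\nu\,U^{-1}$. In case (b) the last term must be absent.

\smallskip
\noindent{\bf Step 1.} Reduction to a compactly supported source.

\smallskip
Define
\[
	(\mathcal KF)(\tau)=\int_{-\infty}^\tau K_{\tau-s}F(s)\,ds,\qquad u_1=\mathcal KF.
\]
Since $\nu$ is nondecreasing, Lemma \ref{lem:semigroup} gives
\begin{equation}\label{eq:K}
	|\mathcal KF|\leq4\nu U^{-1/2}.
\end{equation}
Moreover, $(\pa_\tau-L)u_1=F-F_1$, where $F_1=Vu_1$. The tensor $F_1$ is supported in a fixed compact set and is bounded by $C\nu$. In particular, $\|F_1(\tau)\|_{L^2_f}\leq C\nu(\tau)$.

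\smallskip
\noindent{\bf Step 2.} The neutral modes.

\smallskip
Let $u_2(\tau)=\int_{-\infty}^\tau\Pi_0F_1(s)\,ds$, so that $(\pa_\tau-L)u_2=\Pi_0F_1$. In case (b), $u_2=0$. In case (a), Lemma \ref{lem:semigroup} gives $|\Pi_0F_1|\leq C\nu U^{-1}$. Since $\int_{-\infty}^\tau s^{-2}ds=\sqrt{\nu(\tau)}$, we obtain $|u_2|\leq C\sqrt\nu\,U^{-1}$.

\smallskip
\noindent{\bf Step 3.} The stable and unstable modes.

\smallskip
Let
\[
	u_3(\tau)=\int_{-\infty}^\tau e^{(\tau-s)L}\Pi_-F_1(s)\,ds-\int_\tau^{\tau_0}e^{(\tau-s)L}\Pi_+F_1(s)\,ds.
\]
Then $(\pa_\tau-L)u_3=F_1-\Pi_0F_1$. In both integrals the operator has norm at most $e^{-2\vartheta|\tau-s|}$, while $\nu(s)\leq e^{\vartheta|\tau-s|}\nu(\tau)$ by \eqref{eq:nu}. Hence $\|u_3(\tau)\|_{L^2_f}\leq C\nu(\tau)$.

The local parabolic estimate over the time interval $[\tau-1,\tau]$ now gives $|u_3(\tau)|\leq C\nu(\tau)$ on the support of $V$. Next, $u_3$ is bounded in $L^2_f$ and $K_s$ decays exponentially on $L^2_f$. So Duhamel's formula, started at a time which we let tend to $-\infty$, yields
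\[
	u_3=\mathcal K\,(F_1-\Pi_0F_1+Vu_3).
\]
The tensor in parentheses is bounded by $C\nu U^{-1/2}$. By \eqref{eq:K}, so is $u_3$.

\smallskip
Thus $u=u_1+u_2+u_3$ has the required properties.
\end{proof}

\subsection{A right inverse on the closed manifold}

\begin{lem}\label{lem:inverse}
For all small $T$, the operator $P$ has a linear right inverse $\cS:\cY\to\cX$ whose norm is bounded independently of $T$.
\end{lem}

\begin{proof}
Let $\delta>0$ be small and $T\ll\delta^2$. Constants $C$ do not depend on $\delta$, while constants $C_\delta$ may. Fix a smooth metric $g_*$ on $M$ and set $G_\delta=(1-\zeta_{\delta/8})G+\zeta_{\delta/8}\,g_*$. This family is smooth on $M\times[0,T]$ and equals $G$ on $\{r\geq\delta/8\}$.

Given $F$ with $\|F\|_{\cY}\leq1$, let $h_1=\cS_N(\zeta_\delta F)$, and let $h_2$ solve
\[
	(\pa_t-\Delta_{L,G_\delta})h_2=(1-\zeta_\delta)F\quad\text{on }M\times(0,T],\qquad h_2(0)=0.
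\]
By Lemma \ref{lem:model}, $|h_1|_2\leq Cw$. The source for $h_2$ is supported where $\sigma\leq C_\delta\sqrt t$, so it is bounded by $C_\delta\nu t^{-1/2}$. The maximum principle and the Schauder estimate give $|h_2|_2\leq C_\delta\nu\sqrt t\leq C_\delta\nu\sigma$ on $\{r\geq\delta/4\}$. Hence
\[
	\cS'F=\zeta_{2\delta}\,h_1+(1-\zeta_{\delta/2})\,h_2
\]
defines a linear map $\cS':\cY\to\cX$ of norm at most $C_\delta$. Since each cutoff equals $1$ on the support of the corresponding source,
\[
	P\cS'F-F=(P-\bar P)(\zeta_{2\delta}h_1)+[\bar P,\zeta_{2\delta}]h_1-[P,\zeta_{\delta/2}]h_2.
\]

The two commutators are first order operators with coefficients bounded by $C_\delta$. They are supported in $\{r\geq\delta/4\}$, where $w\leq C_\delta\nu\sigma$ because $t\leq\nu$. So these two terms have $\cY$-norm at most $C_\delta\sqrt T$.

On the support of the first term, $\rho\leq3\delta$, and $G-\bar g(t)$ is $O(\kappa(2\rho))$ in $C^3$ at scale $\sqrt t$. By \eqref{eq:e},
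\[
	t\,\big|(P-\bar P)(\zeta_{2\delta}h_1)\big|_0\leq C\kappa(2\rho)\,w\leq C\kappa(6\delta)\,\nu\sigma+Ce(t)\,\sigma.
\]
Altogether,
\[
	\|P\cS'-I\|\leq C\kappa(6\delta)+C\sup_{t\leq T}\frac{e(t)}{\nu(t)}+C_\delta\sqrt T.
\]
Fix $\delta$ with $C\kappa(6\delta)\leq\frac14$. By \eqref{eq:nu}, the right side is then at most $\frac12$ for all small $T$, and we may take $\cS=\cS'(P\cS')^{-1}$.
\end{proof}

\section{Ricci flows out of conical spaces}\label{sec:existence}

We first solve \eqref{eq:h}. The parameter $H$ below is needed only in Section \ref{sec:nonunique}.

\begin{lem}\label{lem:fixed}
There is $\eta>0$ such that the following holds for all small $T$. For every $H\in\cX$ with $PH=0$ and $\|H\|_{\cX}\leq\eta/4$, there is a unique $h$ with $\|h\|_{\cX}\leq\eta$ and
\begin{equation}\label{eq:fixed}
	h=H+\cS\big(E+Q(h)\big).
\end{equation}
The metrics $\hat g=G+h$ form a smooth solution of \eqref{eq:DT} on $M\times(0,T]$.
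\end{lem}

\begin{proof}
By \eqref{eq:Q} and the bound $t|Rm(G)|_0\leq C$, we have
\[
	t\,|Q(h)-Q(h')|_0\leq C\,(|h|_2+|h'|_2)\,|h-h'|_2
\]
whenever $|h|_2$ and $|h'|_2$ are small. By \eqref{eq:w}, on the ball of small radius $\eta$ in $\cX$,
\[
	\|Q(h)-Q(h')\|_{\cY}\leq C\eta\,\|h-h'\|_{\cX}.
\]
Fix $\eta$ with $C\eta\|\cS\|\leq\frac12$. By Lemma \ref{lem:error} and \eqref{eq:nu}, $\|E\|_{\cY}\to0$ as $T\to0$. So $\|\cS E\|_{\cX}\leq\eta/4$ for small $T$. The right side of \eqref{eq:fixed} is then a contraction of the closed $\eta$-ball into itself. Its fixed point solves \eqref{eq:h}, and it is smooth for $t>0$ by parabolic regularity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\hat g=G+h$ be any of the solutions in Lemma \ref{lem:fixed}, for instance the one with $H=0$. By \eqref{eq:w},
\begin{equation}\label{eq:hsmall}
	|h|_2\leq C\sqrt{\nu(t)}\,\sigma,\qquad|W|\leq C\sqrt{\nu(t)/t}.
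\end{equation}
Let $\psi_t$ be the flow of $-W$ with $\psi_T={\rm id}$, and let $g(t)=\psi_t^*\hat g(t)$. This is a Ricci flow, and $g(t)$ is isometric to $\hat g(t)$. We verify Definition \ref{defn:flow} in two parts.

\smallskip
\noindent{\bf Part I:} Smooth convergence on $X^\circ$.

\smallskip
On a compact subset of $X^\circ$ we have $\sigma\leq C\sqrt t$. Thus
\[
	|h|\leq C\sqrt t,\qquad|\na h|\leq C,\qquad|\na^2h|+|\pa_th|\leq Ct^{-1/2}.
\]
Extend $h$ by zero and $\hat g$ by $g_0$ to $t\leq0$. In local coordinates, each component of $h$ then lies in $W^{2,1}_p$ for $1<p<2$. The coefficients $\hat g^{ij}$ are H\"older continuous, and $\pa_th-\hat g^{ij}\pa_i\pa_jh$ is bounded. Interior $L^p$ estimates give $h\in W^{2,1}_{p,{\rm loc}}$ for all $p<\infty$, so $\na h$ is H\"older continuous up to $t=0$. Schauder estimates for the Cauchy problem now show that $\hat g$, and hence $W$, is smooth on $X^\circ\times[0,T]$.

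For $x\in X^\circ$, there is therefore a unique integral curve $\gamma_x:[0,T]\to M$ of $-W$ with $\gamma_x(0)=x$. Put $\Theta(x)=\gamma_x(T)$. By standard ODE theory, $\Theta$ is an injective local diffeomorphism. Moreover, $\psi_t\circ\Theta(x)=\gamma_x(t)$, so $\psi_t\circ\Theta\to{\rm id}$ in $C^\infty_{\rm loc}(X^\circ)$. Hence $\Theta^*g(t)\to g_0$ in $C^\infty_{\rm loc}(X^\circ)$.

\smallskip
\noindent{\bf Part II:} The geometry near the singular point.

\smallskip
By \eqref{eq:hsmall}, $|Rm(\hat g)|\leq C/t$. This is (ii).

Fix $A\geq2$. The set $\{r\leq A\sqrt t\}$ has diameter at most $C_A\sqrt t$. On its complement, $|\hat g(t)-g_0|\leq CA^{-2}+C\sqrt{\nu(t)}$ by \eqref{eq:asymp} and \eqref{eq:hsmall}. Letting $t\to0$ and then $A\to\infty$ gives the Gromov--Hausdorff convergence in (i).

Finally, \eqref{eq:hsmall} and the definition of $G$ show that
\begin{equation}\label{eq:blowup}
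	t^{-1}(\varphi_t^{-1})^*\hat g(t)\longrightarrow\bar g\quad\text{in }C^2_{\rm loc}(N).
\end{equation}
By (ii) and Shi's estimates \cite{Shi}, all derivatives of the curvature of $t^{-1}g(t)$ are uniformly bounded. So the convergence is smooth in the Cheeger--Gromov sense, which is (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:4D}]
Near each $z$ we have $r^2R_{g_0}-r^2R_{g_c}\to0$, and $r^2R_{g_c}$ does not depend on $r$. Since $R_{g_0}$ is bounded below, $R_{g_c}\geq0$. Lemma \ref{lem:BC} provides an expander on $\R^4/\Gamma_z$ asymptotic to this cone, and Theorem \ref{thm:main}(a) applies. The space $M$ is obtained by replacing each cone over $\rS^3/\Gamma_z$ with $B^4/\Gamma_z$. It is therefore homeomorphic to $X$, and it is smooth if all $\Gamma_z$ are trivial.
\end{proof}

\section{Instability and non-uniqueness}\label{sec:nonunique}

In this section $N$ is smooth. We first show that Lemma \ref{lem:fixed} contains no gauge freedom.

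\begin{lem}\label{lem:gauge}
If two solutions $\hat g_1$ and $\hat g_2$ from Lemma \ref{lem:fixed} give equivalent Ricci flows out of $X$, then $\hat g_1=\hat g_2$.
\end{lem}

\begin{proof}
Let $\psi^i_t$, $\gamma^i_x$ and $\Theta_i$ be associated with $\hat g_i$ as in Section \ref{sec:existence}, and let $D$ be the equivalence. For small $t$, the map
\[
	\Psi_t=\psi^2_t\circ D\circ(\psi_t^1)^{-1}:(M,\hat g_1(t))\to(M,\hat g_2(t))
\]
is an isometry. Since $D\circ\Theta_1=\Theta_2$, it sends $\gamma^1_x(t)$ to $\gamma^2_x(t)$.

\smallskip
\noindent{\bf Step 1.} To show $\max_yd_{G(t)}(y,\Psi_t(y))=o(\sqrt t)$.

\smallskip
Suppose $r(y)\geq5\sqrt t$. On $\{r\geq\sqrt t\}$, the metrics $G(t')$ with $t'\leq t$ are uniformly equivalent to $g_0$. By \eqref{eq:hsmall}, the backward integral curve of $-W_1$ from $(y,t)$ has length at most $C\sqrt{t\nu(t)}=o(\sqrt t)$. It therefore stays in $\{r\geq4\sqrt t\}$, and $y=\gamma^1_x(t)$ for some $x\in X^\circ$. The curve $\gamma^2_x|_{[0,t]}$ obeys the same length bound. This proves the estimate on $\{r\geq5\sqrt t\}$.

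Now take any sequence $t_k\to0$. By \eqref{eq:blowup}, a subsequence of $\varphi_{t_k}\circ\Psi_{t_k}\circ\varphi_{t_k}^{-1}$ converges locally uniformly to a distance preserving map of $(N,\bar g)$. By what we just proved, the limit is the identity on $\{r>5\}$, and hence on all of $N$. This proves the estimate on $\{r\leq5\sqrt t\}$.

\smallskip
\noindent{\bf Step 2.} To show $\Psi_t={\rm id}$ for small $t$.

\smallskip
The maps $u_1=\psi^1_t$ and $u_2=\psi^2_t\circ D$ both solve the harmonic map heat flow from $(M,g_1(t))$ to $(M,G(t))$. Let $d=d_{G(t)}(u_1,u_2)$. By Step 1, $d=o(\sqrt t)$, which is below the injectivity radius of $G(t)$. So $d^2$ is smooth.

Fix a point, a $g_1(t)$-orthonormal frame $\{e_j\}$ there, and the minimizing geodesic $c:[0,1]\to M$ from $u_1$ to $u_2$. Let $J_j$ be the Jacobi field along $c$ with endpoint values $du_1(e_j)$ and $du_2(e_j)$. By the second variation formula,
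\[
	(\pa_t-\Delta)\frac{d^2}2=\frac12\int_0^1\pa_tG(c',c')-\sum_j\int_0^1\big(|J_j'|^2-Rm(J_j,c',J_j,c')\big).
\]
Let $A_j$ be the parallel field along $c$ with $A_j(0)=J_j(0)$. Then $|J_j-A_j|\leq\|J_j'\|_{L^2}$. Since $|Rm(G)|\leq C/t$ and $d^2/t$ is small, Young's inequality gives
\[
	\int_0^1\big(|J_j'|^2-Rm(J_j,c',J_j,c')\big)\geq-\int_0^1Rm(A_j,c',A_j,c')-\frac{Cd^4}{t^2}.
\]
The frame $\{A_j\}$ is $G$-orthonormal up to an error $o(1)$, by \eqref{eq:hsmall}. Also, $\pa_tG=-2Rc(G)+o(1)/t$ by Lemma \ref{lem:error}. Thus the Ricci terms cancel to leading order, and for small $t$,
\[
	(\pa_t-\Delta)d^2\leq\frac{o(1)}{t}\,d^2\leq\frac{d^2}{2t}.
\]
By the maximum principle, $t^{-1/2}\max d^2$ is nonincreasing. By Step 1, it tends to $0$ as $t\to0$. Hence $d=0$.

\smallskip
So $\hat g_1=\hat g_2$ for small $t$. By uniqueness for \eqref{eq:DT} on a closed manifold, they agree on $(0,T]$.
\end{proof}

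\begin{proof}[Proof of Theorem \ref{thm:nonunique}]
For $v$ in the $I$-dimensional range of $\Pi_+$, define
\[
	H^0_v=\nu(T)\,\zeta_1\cdot t\varphi_t^*\big(e^{(\tau-\tau_0)L}v\big),\qquad H_v=H^0_v-\cS PH^0_v,
\]
where $\tau_0=\log T$. Then $PH_v=0$. By Lemma \ref{lem:semigroup}, the Schauder estimate and \eqref{eq:nu},
\[
	|H^0_v|_2\leq C\nu(T)(t/T)^{2\vartheta}\sigma^2\|v\|\leq C\nu(t)\sigma^2\|v\|.
\]
Before the cutoff is applied, $H^0_v$ is annihilated by $\bar P$. The cutoff acts where $\rho\geq\frac12$. So, by \eqref{eq:e},
\[
	t\,|PH^0_v|_0\leq C(\kappa(2\rho)+\rho)\,\nu\sigma^2\|v\|\leq Ce(t)\,\nu\sigma\|v\|.
\]
It follows that $\|H_v\|_{\cX}\leq C\|v\|$ and $|H_v-H^0_v|\leq Ce(T)\|v\|$. On the other hand, $\max|H^0_v(T)|\geq C^{-1}\nu(T)\|v\|$. Since $e(T)=o(\nu(T))$, the linear map $v\mapsto H_v$ is injective for small $T$.

For small $\|v\|$, let $h_v$ be the solution in Lemma \ref{lem:fixed} with $H=H_v$. By Section \ref{sec:existence}, it gives a Ricci flow out of $X$ modeled on $N$. Equation \eqref{eq:fixed} recovers $H_v$ from $h_v$, so $v\mapsto h_v$ is injective. By Lemma \ref{lem:gauge}, these flows are pairwise inequivalent.
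\end{proof}

\section{Unstable expanders with positive scalar curvature}\label{sec:examples}

Let $m=n-2\geq2$. We consider solitons $Rc+\na^2f=-\lambda g$ on $\R^2\times\rS^m$ of the form
\[
	g=ds^2+a(s)^2d\theta^2+b(s)^2g_{\rS^m},\qquad f=f(s),
\]
with $a(0)=b'(0)=f(0)=f'(0)=0$, $a'(0)=b(0)=1$ and $f''(0)=-c/2$. Here $c,\lambda\geq0$ are parameters. Smooth solutions near $s=0$ exist by \cite{Buzano}, and complete expanders of this type were studied in \cite{BDGW,Rajan}. We shall find a range of parameters in which the soliton is close to the Schwarzschild metric near its core, while the sphere factor of its link is small.

Put
\[
	x=a'/a,\qquad y=b'/b,\qquad\xi=x+my-f',\qquad p=x^2+my^2.
\]
The soliton equation becomes
\begin{equation}\label{eq:ode}
	x'=\lambda-\xi x,\qquad y'=\lambda+\frac{m-1}{b^2}-\xi y,\qquad\xi'=\lambda-p.
\end{equation}
Hamilton's identity reads $f''+\xi f'=2\lambda f-c$. In view of \eqref{eq:ode}, this is equivalent to
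\begin{equation}\label{eq:conserved}
	\xi^2=c-2\lambda f+m\lambda+p+m(m-1)b^{-2}.
\end{equation}
With $\omega=ab^me^{-f}$, integration gives
\[
	\omega x=1+\lambda\int_0^s\omega,\qquad\omega y=\int_0^s\Big(\lambda+\frac{m-1}{b^2}\Big)\omega,\qquad-\omega f'=\int_0^s(c-2\lambda f)\,\omega.
\]
Therefore $x,y>0$ and $f'\leq0$, and so $b\geq1$ and $\xi\geq\sqrt c$ by \eqref{eq:conserved}. By \eqref{eq:ode}, the positive functions $x,y,\xi$ have derivatives bounded above. Hence the solution exists for all $s$, and $g$ is complete.

Near $s=0$, the three integral equations are a contraction for $(a/s,b,f)$. So the solution is unique, and it depends continuously on $(c,\lambda)$ on compact sets. The same holds for its curvature, which the soliton equation expresses through first derivatives. For $c=\lambda=0$ the solution is the Riemannian Schwarzschild metric, with $f=0$.

\begin{lem}\label{lem:thin}
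Fix $c>0$. There is a constant $C$ such that $\limsup_{s\to\infty}b^2/s^2\leq C\lambda$ for all small $\lambda>0$. Moreover, $\xi\geq(1+\lambda s)/C$ for $s\geq1$.
\end{lem}

\begin{proof}
Constants may depend on $c$ and $m$, but not on $\lambda$. The values of the solution at $s=1$ are bounded uniformly in $\lambda$. By \eqref{eq:ode} and Young's inequality,
\[
	p'=2\lambda(x+my)+2m(m-1)yb^{-2}-2\xi p\leq\frac{(m+1)\lambda^2}{\xi}+2m(m-1)yb^{-2}-\xi p.
\]
Since $\int_1^\infty yb^{-2}\leq\frac12$ and $\xi\geq\sqrt c$, we get
\[
	A(s):=\int_1^s\xi p\leq C(1+\lambda^2s).
\]
Hence $\int_1^sp\leq C(1+\lambda^2s)$. For small $\lambda$, \eqref{eq:ode} then gives $\xi\geq\lambda s/2-C$. Together with $\xi\geq\sqrt c$, this yields $\xi\geq(1+\lambda s)/C$. Integrating by parts,
\begin{equation}\label{eq:pint}
	\int_1^\infty\frac p\xi\,ds\leq C\int_1^\infty\frac{A'\,ds}{(1+\lambda s)^2}=2C\lambda\int_1^\infty\frac{A\,ds}{(1+\lambda s)^3}\leq C.
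\end{equation}

Now let $B=\lambda b^2+m-1$ and $k=\lambda b^2/(B\xi)\leq1/\xi$. By \eqref{eq:ode},
\[
	(\log B)'=\frac{2\lambda}{\xi}-2ky',\qquad(\log\xi^2)'=\frac{2\lambda}\xi-\frac{2p}\xi,\qquad\frac{k'}{k}\leq2y+\frac p\xi.
\]
Using $2y^2\leq p$ and $y\leq\xi$, we obtain
\[
	\Big(\log\frac B{\xi^2}+2ky\Big)'=\frac{2p}{\xi}+2k'y\leq\frac{6p}\xi.
\]
By \eqref{eq:pint}, $\lambda b^2\leq B\leq C\xi^2$. Since $\xi\leq\lambda s+C$, the lemma follows.
\end{proof}

\begin{lem}\label{lem:conical}
For $c$ and $\lambda$ as in Lemma \ref{lem:thin}, the soliton is asymptotic to a cone of the form $dr^2+r^2(a_\infty^2d\theta^2+b_\infty^2g_{\rS^m})$, with $a_\infty>0$ and $b_\infty=\lim b/s>0$.
\end{lem}

\begin{proof}
Here constants may depend on $\lambda$. Since $\xi$ is comparable to $s$ for $s\geq1$, variation of constants gives
\begin{equation}\label{eq:gain}
	u'+\xi u=O(s^l)\quad\Longrightarrow\quad u=O(s^{l-1}).
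\end{equation}
In particular, $x,y=O(s^{-1})$, and so $\xi=\lambda s+O(1)$. We have $(\log b)'=y\geq(\lambda-y')/\xi$, and $\int_1^sy'/\xi$ is bounded, as one sees by integrating by parts. Hence $b\geq s/C$. With Lemma \ref{lem:thin}, $b$ is comparable to $s$.

Suppose that $\xi^{(j)},b^{(j)}=O(s^{1-j})$ for $j\leq J$. Differentiate the first two equations of \eqref{eq:ode} $j$ times and apply \eqref{eq:gain}, successively for $j=0,\dots,J$. This gives $x^{(j)},y^{(j)}=O(s^{-1-j})$ for $j\leq J$. The equations $\xi'=\lambda-p$ and $b'=yb$ then give the hypothesis for $J+1$. By induction, these bounds hold for all $j$.

The sectional curvatures of the coordinate planes are $-x'-x^2$, $-y'-y^2$, $-xy$ and $b^{-2}-y^2$. Covariant derivatives involve only $d/ds$ and multiplication by $x$ and $y$. Hence $|\na^jRm|=O(s^{-2-j})$ for all $j$, and the soliton is asymptotically conical by Section \ref{subsec:ac}. Finally, \eqref{eq:ode} shows that both $x$ and $y$ equal $\lambda/\xi+O(s^{-3})=s^{-1}+O(s^{-2})$. So $a/s$ and $b/s$ have positive limits.
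\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unstable}]
Lemma \ref{lem:schw} provides a compactly supported tensor of the form
\[
	u=\phi(s)\big(m(ds^2+a^2d\theta^2)-2b^2g_{\rS^m}\big)
\]
for which
\[
	\int\big(2\langle Rm(u),u\rangle-|\na u|^2\big)e^{-f}dV>0
\]
when $c=\lambda=0$. By continuity, the inequality persists, with the same $\phi$, for all small $c$ and $\lambda$.

Fix such a $c>0$. By Lemmas \ref{lem:thin} and \ref{lem:conical}, we can choose $\lambda>0$ so small that the soliton is asymptotically conical with $b_\infty^2<\frac{m-1}{m+1}$. After scaling to the normalization \eqref{eq:soliton}, it is an unstable expander. Its cone has scalar curvature
\[
	r^{-2}\big(m(m-1)b_\infty^{-2}-m(m+1)\big)>0.
\]

In particular, $R>0$ outside a compact set. As noted in \cite[Section 3]{CX}, Chan's theorem \cite{Chan} then gives $R>0$ everywhere. One can also see this directly. The operator $\mathcal D=\Delta_f+1+\frac2nR$ satisfies
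\[
	\mathcal DR=-2|Rc|^2+\tfrac2nR^2\leq0,\qquad\mathcal De^{2f/n}=-\tfrac2n\big(1-\tfrac2n\big)|\na f|^2e^{2f/n}\leq0.
\]
By the strong maximum principle, the nonconstant function $Re^{-2f/n}$ cannot attain a nonpositive minimum.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nonunique}]
Let $(\Sigma,g_\Sigma)$ be the link of the expander in Theorem \ref{thm:unstable}, so that $R_\Sigma>(n-1)(n-2)$. Let $X$ be the completion of $(0,\pi)\times\Sigma$ with the metric $g_0=dr^2+\sin^2r\,g_\Sigma$. This is a conical space with two singular points and $\kappa(r)=O(r^2)$. Its scalar curvature is
\[
	\frac{R_\Sigma-(n-1)(n-2)}{\sin^2r}+n(n-1)>0.
\]
Apply Theorem \ref{thm:nonunique} with this expander at both points. Then $I\geq2$, and $M$ is the double of $B^2\times\rS^{n-2}$, which is $\rS^2\times\rS^{n-2}$.
\end{proof}

\appendix
\section{Instability of the Schwarzschild metric}

The instability of the Riemannian Schwarzschild metric is well known; in dimension four it goes back to Gross--Perry--Yaffe \cite{GPY}. We record an explicit test tensor which works in all dimensions. For $m\geq2$, the metric on $\R^2\times\rS^m$ is
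\[
	g=\Phi\,d\theta^2+\Phi^{-1}db^2+b^2g_{\rS^m},\qquad\Phi=1-b^{1-m},\qquad b\geq1,
\]
where now $\theta$ has period $4\pi/(m-1)$. Let $u_0=mg-(m+2)b^2g_{\rS^m}$.

\begin{lem}\label{lem:schw}
There is a smooth compactly supported function $\phi$ of $b$ such that $u=\phi u_0$ satisfies $\int\big(2\langle Rm(u),u\rangle-|\na u|^2\big)dV>0$.
\end{lem}

\begin{proof}
Put $\mu=b^{-m-1}$. The sectional curvature is $\frac12m(m-1)\mu$ on the $\R^2$ factor, $-\frac12(m-1)\mu$ on mixed planes, and $\mu$ on planes tangent to $\rS^m$. The tensor $u_0$ has eigenvalues $m$ on $\R^2$ and $-2$ on $\rS^m$. Hence
\[
	2Rm(u_0)=(m-1)(m+2)\mu\,u_0,\qquad|u_0|^2=2m(m+2).
\]
Moreover, $u_0$ is parallel in the $b$ direction, and $|\na u_0|^2=(m+2)\Phi b^{-2}|u_0|^2$. For $\phi=b^{-m-2}$, the integral is therefore a positive multiple of
\begin{align*}
	&\int_1^\infty\Big((m-1)(m+2)b^{-m-1}-(m+2)(m+3)\Phi b^{-2}\Big)b^{-m-4}\,db\\
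	&\qquad=\frac{m-1}2-\frac{(m-1)(m+3)}{2(m+5)}=\frac{m-1}{m+5}>0.
\end{align*}
Cutting off $\phi$ at a large radius preserves the inequality.
\end{proof}

\end{document}
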